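\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{facts}[thm]{Facts}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\SF}{sf}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[From Seiberg--Witten to Smale]{From Seiberg--Witten to Smale:\\ Closing and Connecting Orbits of Singular Closed 2-Forms}
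\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed 3-manifold, the Seiberg--Witten equations perturbed by a large harmonic 2-form with zeros produce closed orbits together with flow lines that join the zeros. We obtain such orbits for almost every member of a monotone family of closed 2-forms with hyperbolic zeros and rational cohomology class. No harmonic, contact or stability hypothesis is needed. We deduce a $C^\infty$ closing and connecting lemma for all divergence-free vector fields on closed oriented 3-manifolds: generically, the zeros are paired off by transverse saddle connections, and the closed orbits and saddle connections together are dense. By creating zeros on purpose, we also extend the Hutchings--Taubes chord theorem from contact manifolds to almost every energy level of a proper Hamiltonian on an exact symplectic 4-manifold.
\end{abstract}

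\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Taubes's theorem $SW\Rightarrow Gr$ \cite{T1} extracts pseudo-holomorphic curves from solutions of the Seiberg--Witten equations perturbed by a large multiple of a symplectic form. In \cite{T2} he allowed the form to have zeros, provided that it is harmonic. Lee \cite{Le} carried this over to manifolds with cylindrical ends. What happens at the ends is a three-dimensional theorem, which we recall first.

Let $Y$ be a closed, connected, oriented 3-manifold with a volume form. Closed 2-forms $\omega$ correspond to divergence-free vector fields $X$ by $\omega=\iota_X\mathrm{vol}$, and we speak of the zeros and orbits of either. A hyperbolic zero $p$ has index $\ind(p)=-1$ if its unstable manifold is two-dimensional, and $\ind(p)=+1$ if its stable manifold is two-dimensional. A \emph{connection} is a nonconstant orbit that converges to a zero at each end. A \emph{t-orbit} is a finite sum $\Gamma=\sum m_j\gamma_j$ of closed orbits and connections, with positive integer weights, such that
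\begin{equation}\label{eq:bdry}
\partial\Gamma=\sum_{p\in\omega^{-1}(0)}\ind(p)\,p .
\end{equation}

\begin{thm}[\cite{T2}; {\cite[Theorem 1.3]{Le}}]
Let $\omega$ be harmonic, with nondegenerate zeros. Consider solutions, in a fixed $\mathrm{Spin}^c$ structure, of the Seiberg--Witten equations perturbed by $r_n\omega$, where $r_n\to\infty$. Then along a subsequence their curvature concentrates on a t-orbit.
\end{thm}

Harmonicity supplies an energy bound, because the pairing of the curvature with the closed form $*\omega$ is topological. A general divergence-free vector field comes with no such bound. This article provides a substitute and draws its dynamical consequences.

\subsection{Stating the main theorems}

Call $\omega$ \emph{rational} if $[\omega]$ is a real multiple of an integral class. Exact forms are rational. Call a 1-form $\lambda$ \emph{positive} for $\omega$ if $\lambda(X)\ge c|X|^2$ for some $c>0$.

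\begin{defn}
A \emph{monotone family} is a smooth family $\omega_s=\omega+d\xi_s$ of closed 2-forms, with $s$ in an open interval, such that the zeros of $\omega_s$ are hyperbolic and independent of $s$, and $\lambda_s:=\partial_s\xi_s$ is positive for $\omega_s$.
\end{defn}

Every closed 2-form with hyperbolic zeros belongs to such a family.

\begin{thm}[existence of t-orbits]\label{thm:A}
Let $\{\omega_s\}$ be a monotone family of rational forms. For almost every $s$, the form $\omega_s$ has a nonempty t-orbit, and the following hold.
\begin{itemize}
\item[(a)] Suppose that $\omega_s=d\alpha_s$, where $\partial_s\alpha_s=\lambda_s$, and that $\cH(s):=\int_Y\alpha_s\wedge\omega_s$ is positive. Then, with the supremum taken over nonempty t-orbits of $\omega_s$,
\[
\sup_\Gamma\ \frac{\int_\Gamma\alpha_s}{\int_\Gamma\lambda_s}\ \ge\ \frac{\cH(s)}{\int_Y\lambda_s\wedge\omega_s}.
\]
\item[(b)] If $[\omega]\ne0$, then $\omega_s$ has two t-orbits whose difference is a cycle Poincar\'e dual to a nonzero multiple of $[\omega]$.
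\end{itemize}
\end{thm}

A connection is \emph{principal} if it runs from a zero of index $-1$ to one of index $+1$. It is \emph{transverse} if, moreover, the two invariant surfaces containing it meet transversely along it.

\begin{thm}[closing and connecting]\label{thm:B}
A $C^\infty$-generic divergence-free vector field on $Y$ has hyperbolic zeros and the following properties.
\begin{itemize}
\item[(a)] Its zeros can be partitioned into pairs, each joined by a transverse connection.
\item[(b)] The union of its nondegenerate closed orbits and its transverse connections is dense in $Y$.
\end{itemize}
The same is true of $\omega+d\xi$, for any rational closed 2-form $\omega$ and a $C^\infty$-generic 1-form $\xi$.
\end{thm}

\begin{thm}[chords]\label{thm:C}
Let $H$ be a proper smooth function on an exact symplectic 4-manifold, and let $\Lambda$ be a properly embedded Lagrangian surface. For almost every $E\in\R$, each component $L$ of $\Lambda\cap H^{-1}(E)$ has a chord, that is, a Hamiltonian trajectory of positive duration that begins and ends on $L$.
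\end{thm}

\begin{rem}
By Theorem \ref{thm:B}(b), closed orbits are generically dense outside the closure of the connections. I have not been able to decide whether closed orbits alone are generically dense when zeros are present, and this is not claimed.
\end{rem}

\subsection{Motivations and applications}

\subsubsection*{(a) Closing and connecting lemmas}
Smale's tenth problem \cite{Sm} asks for a closing lemma in the $C^r$ topology with $r>1$. In the $C^1$ topology, conservative systems satisfy both the closing lemma \cite{PR} and the connecting lemma \cite{Ha,WX}. Theorem \ref{thm:B} gives $C^\infty$ statements of both kinds, with no assumption on the three-dimensional conservative flow one starts from. Zeros have to be faced here, since hyperbolic ones survive every small perturbation.

\subsubsection*{(b) The chord conjecture}
Let $L$ be a Legendrian knot in a closed contact 3-manifold $Y$. Apply Theorem \ref{thm:C} to $\R\times L$ in the symplectization $\R\times Y$, with $H$ the projection to $\R$. All levels have the same orbits, so $L$ has a Reeb chord. This is the theorem of Hutchings and Taubes \cite{HT}. The proof given here uses neither embedded contact homology nor its cobordism maps.

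\subsubsection*{(c) Curl eigenfields}
The words ``almost every'' can be dropped from Theorem \ref{thm:A} whenever the orbits do not depend on $s$.

\begin{cor}\label{cor:curl}
Let $\alpha$ be a 1-form with nondegenerate zeros such that $*d\alpha=\varkappa\alpha$ for some metric and some constant $\varkappa\ne0$. Then $d\alpha$ has a nonempty t-orbit. In particular, every zero is joined to another zero by a flow line. The same holds for a rational harmonic 2-form with nondegenerate zeros.
\end{cor}

\subsection{Relation to existing literature}

Smooth closing lemmas are known for Reeb flows \cite{Ir}, for area-preserving surface maps \cite{AI,CPZ,EH}, and for geodesible volume-preserving flows \cite{CEP}. None of these flows has zeros, and each has a geometric structure that bounds the lengths of the relevant orbits. For energy levels without such a structure, see \cite{FH,Pr}. Herman's example \cite{He} shows that rationality is needed in the last assertion of Theorem \ref{thm:B}. Almost existence of chords is known under a finiteness assumption on a relative capacity \cite{LR}.

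The closest antecedent of our analysis is Taubes's note \cite{T4}, which adapts \cite{T3} to nowhere zero exact forms and obtains either a closed orbit or an invariant measure. It contains the estimate of the Chern--Simons functional by $r^{1-\varepsilon}$ times the energy. We read that estimate as a transport inequality in the two variables $r$ and $s$, after which Struwe's monotonicity argument \cite{St} applies. The computation of the leading term follows \cite{CHR,Sun}, and the use of the eta invariant follows \cite{CS}. The estimates near the zeros are versions, for non-harmonic forms, of those in \cite{T2} and \cite[\S3.2]{Le}.

Irie's argument \cite{Ir} does not yield Theorem \ref{thm:B}(b), because our min-max values need not be absolutely continuous in the limit $r\to\infty$. In its place we use convex duality in the spirit of Sullivan \cite{Su}, together with a modification of the flow. The mirror symmetry in that modification is the usual device for building plugs; compare \cite{Ku}.

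\subsection{Conventions and notation}
The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on $r$, on the solution, or on the degree $k$ of Section \ref{sec:sw}, and they are uniform for $s$ in a compact interval. Unmarked integrals are over $Y$. We write $Z=\omega^{-1}(0)$ and $\Delta=d^*d$, and $(\cdot)_+$ is the positive part of a function or a 3-form. A 1-chain $\Theta$ is regarded as a distributional 2-form by $\int b\wedge\Theta=\int_\Theta b$. Small perturbations are $C^\infty$-small unless stated otherwise.

Sections 2 and 3 contain the dynamical and gauge-theoretic preliminaries. Section 4 gives the a priori estimates, and Section 5 proves Theorem \ref{thm:A}. Section 6 extends its inequality to primitives with singularities. The other results are proved in Section 7.

\section{Preliminaries: the $Gr$ side}

\subsection{The flow near a zero}\label{sec:zero}
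At a hyperbolic zero, choose coordinates $x=(x_u,x_s)$ in which the linearized flow expands $|x_u|$ and contracts $|x_s|$. Put $h_2=|x_u|^2-|x_s|^2$ and $h_1=h_2/|x|$. The partial derivatives of $h_1$ with respect to $|x_u|^2$ and $-|x_s|^2$ lie between $1/(2|x|)$ and $2/|x|$. Hence, near the zero,
\begin{equation}\label{eq:lyap}
Xh_2\ge c|X|^2,\qquad Xh_1\ge c|X| .
\end{equation}
The function $h_1$ is Lipschitz. So an orbit segment contained in a small ball of radius $\delta$ about the zero has length $O(\delta)$. A half-orbit that stays in the ball converges to the zero, and every nonconstant orbit leaves the ball. Patching the forms $dh_2$ with $*\omega$ gives a positive form $\lambda$ that is closed near $Z$, and then $\omega+s\,d\lambda$ is a monotone family for small $s$.

\subsection{Perturbing orbits}
Let $\cP(\omega)$ be the set of closed orbits and principal connections of a form with hyperbolic zeros. Nondegenerate closed orbits and transverse connections persist under small perturbations, and the integral of a fixed 1-form over them varies continuously.

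\begin{lemma}\label{lem:normal}
Let $\gamma\in\cP(\omega)$. There are arbitrarily small $\xi$, supported in a given neighborhood of $\gamma$, such that $\gamma$ is a nondegenerate closed orbit or a transverse connection of $\omega+d\xi$. If $\gamma$ is closed, we may also arrange that near $\gamma$ there are coordinates $(v,z)\in\R^2\times\R/\Z$ with
\begin{equation}\label{eq:normal}
\omega+d\xi=dv_1\wedge dv_2+dP\wedge dz,
\end{equation}
where $P(v,z)$ is an even polynomial in $v$ and $P(0,z)=0$.
\end{lemma}

\begin{proof}
In a flow box, adding $d(P\,dz)$ with $P$ quadratic in $v$ near $v=0$ keeps the orbit $v=0$ and changes its linearized holonomy by any small element of $SL_2(\R)$. This makes a connection transverse. For a closed orbit, it lets us assume that the eigenvalues $\nu^{\pm1}$ of the linearized return map are not roots of unity.

By Darboux's theorem on transverse discs, the form near a closed orbit is as in \eqref{eq:normal} with a smooth $P=O(|v|^2)$. On homogeneous polynomials of odd degree $j$, the linearized return map has the eigenvalues $\nu^{j-2i}\ne1$. So the Birkhoff normalization removes the odd terms of $P$ up to any order. Cutting off the Taylor remainder near $v=0$ is an exact perturbation, which can be made small in any given $C^m$ norm.
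\end{proof}

\begin{lemma}\label{lem:principal}
Let $\{\omega_s\}$ be a smooth family of closed 2-forms with fixed hyperbolic zeros. Let $N$ be a closed neighborhood of $Z$ that contains no one-dimensional separatrix of any $\omega_s$ entirely. There are arbitrarily small $\xi$, vanishing on $N$, such that for almost every $s$ all connections of $\omega_s+d\xi$ are principal.
\end{lemma}

\begin{proof}
A connection that is not principal is a one-dimensional separatrix. It has a point outside $N$, where an exact perturbation can displace it in any transverse direction. Let $\xi$ range over a separable Banach space of smooth forms that is dense among those vanishing on $N$. The pairs $(\xi,s)$ admitting such a connection then form countably many submanifolds of positive codimension. Their projections to the space of $\xi$ are Fredholm of index at most zero. By the Sard--Smale theorem, a generic $\xi$ has only countably many bad values of $s$.
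\end{proof}

\section{Preliminaries: the $SW$ side}\label{sec:sw}

\subsection{Setup}
Fix a metric. We use the theory of \cite{KM} for $Y$ with its orientation reversed, but keep integrating over $Y$. Let $\fs$ be a $\mathrm{Spin}^c$ structure, with spinor bundle $S$, Clifford multiplication $\rho$, and a reference connection $B_0$ whose determinant has curvature $2i\theta$. Thus $c_1(\fs)=-[\theta]/\pi$. For a real 1-form $a$, let $\nabla$ and $D_a$ be the covariant derivative and Dirac operator of $B_0+ia$. For a closed 2-form $\mu$, put
\[
L_\mu(a,\Psi)=-\tfrac12\int a\wedge da+\int a\wedge\mu+\tfrac12\int\langle D_a\Psi,\Psi\rangle .
\]
This is the Chern--Simons--Dirac functional, perturbed by the form $\mu+\theta$. Its critical points are the solutions of
\begin{equation}\label{eq:SW}
da=\mu-q(\Psi),\qquad D_a\Psi=0,
\end{equation}
where the real 2-form $q(\Psi)$ is defined by $i\rho(q(\Psi))=-(\Psi\Psi^*)_0$. We work in one of two settings.
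\begin{itemize}
\item[(E)] $\theta=0$, and $\mu$ is exact.
\item[(N)] $[\theta]\ne0$, and $[\mu]$ is a positive multiple of $[\theta]$.
\end{itemize}
In (N) the perturbation is negatively monotone and there are no reducible solutions. In both settings we divide only by the gauge transformations whose class in $H^1(Y;\Z)$ pairs trivially with $[\theta]$. These preserve $L_\mu$. They also preserve the spectral flow $\SF(a,\Psi)$ of the extended Hessian from $(a,\Psi)$ to a fixed configuration.

Let $\fq$ be a generic element of the Banach space of tame perturbations in \cite[\S11.6]{KM}, and let $f_\fq$ be its primitive with $f_\fq(0,0)=0$. The Floer complex $\check C_*(\mu,\fq)$ is then $\Z$-graded and finitely generated in each degree. In (N), it is the usual cyclically graded complex, unrolled periodically. The \emph{action} of a generator is the value of $L_\mu+f_\fq$ on it.

\begin{facts}\label{facts}
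(1) An irreducible generator has degree $\SF$. A reducible generator is boundary-stable, and its degree differs by a bounded amount from $\SF+2j$ for some $j\ge0$ \cite[\S\S14.4, 14.6]{KM}.

(2) In (E), there are arbitrarily large $k$ such that $H_k(\check C)\ne0$ and the map $i_*\colon\overline{HM}_k\to H_k(\check C)$ is onto. Indeed $\overline{HM}_*$ is nonzero and 2-periodic \cite[Corollary 35.1.3]{KM}, while $\widehat{HM}_*$ vanishes in high degrees.

(3) In (N), $H_*(\check C)\ne0$ for all but finitely many $\fs$. Indeed, the unperturbed Floer groups vanish for all but finitely many $\fs$ \cite[Proposition 3.1.1]{KM}. When they vanish, the negatively monotone group is isomorphic to the balanced group $\overline{HM}_*(\fs,c_b)$ \cite[\S\S31.1, 31.5]{KM}. The latter is nonzero for every non-torsion $\fs$; see \cite{CPZ} and \cite[\S2.1]{CPPZ}.
\end{facts}

\subsection{Min-max values}
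Fix a degree $k$ with $H_k(\check C)\neq0$; in (E), take it as in Facts \ref{facts}(2). Let $\mathfrak c(\mu,\fq)$ be the least number such that the generators of at most that action span a nonzero homology class of degree $k$.

\begin{lemma}\label{lem:lip}
The limit $\mathfrak c(\mu)=\lim_{\fq\to0}\mathfrak c(\mu,\fq)$ exists. The function $\mathfrak c(t\mu+d\xi)$ is locally Lipschitz in $t>0$ and $\xi$, with respect to the $C^1$ norm of $\xi$. In (E), $\mathfrak c(d\alpha)\le\frac12\int\alpha\wedge d\alpha$.
\end{lemma}

\begin{proof}
Let $\mu_1-\mu_0=\varepsilon\mu_0+d\xi$. Join $(\mu_0,\fq_0)$ to $(\mu_1,\fq_1)$ by a path $(\mu_t,\fq_t)$ that is constant outside $[0,1]$. Take $\mu_t$ on the straight segment, and $\fq_t$ of the generic cut-off form in \cite[\S24.1]{KM}. Set
\[
\delta=|\varepsilon|+\|\xi\|_{C^1}+\sup\nolimits_t\big(\|\fq_t\|+\|\partial_t\fq_t\|\big).
\]
The last term can be made to tend to zero with $\fq_0$ and $\fq_1$. Let $\gamma(t)=(a,\Psi)$ be a downward gradient trajectory of $L_{\mu_t}+f_{\fq_t}$, and let $A(t)$ be its action. The Weitzenb\"ock formula and the tameness of $\fq_t$ give, at each time,
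\[
\|da\|_{L^2}^2+\|\nabla\Psi\|_{L^2}^2+\|\Psi\|_{L^4}^4\le C\big(1+\|\dot\gamma\|_{L^2}^2\big).
\]
We also have $|f_\fq|\le C\|\fq\|(1+\|da\|^2_{L^2}+\|\Psi\|_{L^2}^2)$; see \cite[\S3.2]{Le} for both inequalities. Next, $\int a\wedge d\xi=\int\xi\wedge da$ and $|\int a\wedge da|\le C\|da\|_{L^2}^2$. The definition of $L_{\mu_t}$ therefore bounds $|\int a\wedge\mu_t|$ by $C(1+|A|+\|\dot\gamma\|^2)$. For small $\delta$ we conclude that
\begin{equation}\label{eq:gronwall}
A'\le-\tfrac12\|\dot\gamma\|^2+C\delta\,(1+|A|)\,1_{[0,1]} .
\end{equation}

By Gronwall's inequality, this bounds the energy of the trajectories between two given generators. The same holds for the homotopies that compare a path, followed by its reverse, with a constant path. So the construction of \cite[\S\S24--25, 31]{KM} gives a degree-preserving continuation isomorphism. By \eqref{eq:gronwall} again,
\[
\mathfrak c(\mu_1,\fq_1)\le\mathfrak c(\mu_0,\fq_0)+C\delta\big(1+|\mathfrak c(\mu_0,\fq_0)|\big).
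\]
This and the symmetric inequality prove the first two assertions.

In (E), every class of degree $k$ is represented by a cycle in the image of the chain map $i$. Such a cycle consists of reducibles and of end points of trajectories issuing from reducibles. As $\fq\to0$, the actions of all reducibles tend to $\frac12\int\alpha\wedge d\alpha$.
\end{proof}

Let $\cS(\mu)$ be the set of solutions of \eqref{eq:SW} that have $L_\mu=\mathfrak c(\mu)$ and are limits of degree $k$ generators for some sequence $(\mu_n,\fq_n)\to(\mu,0)$. By compactness of critical points \cite[\S\S10.7, 11.6]{KM}, this set is nonempty. Moreover, if $\mu_n\to\mu$, then any sequence of elements of $\cS(\mu_n)$ subconverges to an element of $\cS(\mu)$. In (N), the bound on the action controls the remaining gauge transformations.

\begin{lemma}\label{lem:deriv}
Let $\mu(x)$ depend smoothly on $x$ in an open subset of $\R^2$. For every $x$ and every vector $v$,
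\[
\limsup_{t\downarrow0}\frac{\mathfrak c(\mu(x+tv))-\mathfrak c(\mu(x))}{t}\le\max_{(a,\Psi)\in\cS(\mu(x))}\int a\wedge\partial_v\mu .
\]
\end{lemma}

\begin{proof}
Exact perturbations suffice for transversality at irreducible solutions; compare \cite{Fr}. To see this, let $(b,\Phi)$ be in the kernel of the Hessian and orthogonal to all exact variations of $\mu$. Then $db=0$. Where $\Psi\ne0$, the linearized equations give first $\Phi=ig\Psi$ with $g$ real, and then $b=-dg$. The zero set of $\Psi$ has Hausdorff dimension at most one \cite{Ba}, so its complement is connected and carries $H_1(Y)$. Hence $g$ extends smoothly, and $(b,\Phi)$ is an infinitesimal gauge transformation.

Thus there are $\xi_n\to0$ such that the irreducible solutions for the family $\mu(x)+d\xi_n$ form a second countable manifold. Almost every $x$ is a regular value of its projection, and the solutions over regular values lie on countably many smooth local branches. Along a branch, the derivative of the action in the direction $v$ is $\int a\wedge\partial_v\mu$. The common action of the reducibles obeys the same formula. Two Lipschitz functions have the same derivative almost everywhere on the set where they agree. So for almost every $x$,
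\[
\partial_v\,\mathfrak c(\mu(x)+d\xi_n)=\int a\wedge\partial_v\mu\quad\text{for some }(a,\Psi)\in\cS(\mu(x)+d\xi_n).
\]
By the compactness noted above, for large $n$ and near a given point, the right side exceeds the maximum in the statement by at most any prescribed $\varepsilon>0$. Integrate, and let $n\to\infty$.
\end{proof}

\section{A priori estimates}

Let $\omega=\omega_s$ belong to a monotone family, put $\lambda=\lambda_s$, and let $(a,\Psi)$ solve \eqref{eq:SW} with $\mu=r\omega$ and $r\ge1$. Put $w=|\omega|$. Near $Z$ this is comparable to the distance from $Z$, so $w^{-2}$ is integrable. On $Y\setminus Z$, split $S=S_0\oplus S_1$ into the eigenbundles on which $i\rho(\omega)$ equals $-w$ and $+w$. Write $\Psi=(2r)^{1/2}\psi$ and $\psi=\psi_0+\psi_1$. Let $\nabla'$ be the diagonal part of $\nabla$. The tensor $\nabla-\nabla'$ does not depend on $a$. It is $O(w^{-1})$, and its derivative is $O(w^{-2})$.

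\subsection{Pointwise estimates}

\begin{lemma}\label{lem:ptw}
We have $|\psi|\le C$ and $|da|\le Cr$. There is a constant $K$ such that the function $e=r(w-|\psi|^2)+(K+1)w^{-2}$ satisfies, on $Y\setminus Z$,
\begin{equation}\label{eq:ptw}
e\ge w^{-2},\qquad r^2w^3|\psi_1|^2\le Ce,\qquad |da-e\,\omega/w|\le Cw^{-1}e^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula reads
\begin{equation}\label{eq:weitz}
\nabla^*\nabla\psi+r|\psi|^2\psi+rw(\psi_1-\psi_0)=O(|\psi|).
\end{equation}
The maximum principle gives $|\psi|\le C$, and so $|da|\le Cr$. Put $u=w-|\psi|^2$. Since $|\Delta w|\le C/w$,
\begin{equation}\label{eq:u}
\tfrac12\Delta u+r|\psi|^2u\ge|\nabla\psi|^2-C/w .
\end{equation}
The function $y=u+Kr^{-1}w^{-2}$ tends to $+\infty$ at $Z$. At a negative minimum we would have $-u>Kr^{-1}w^{-2}$ and $|\psi|^2=w-u$, and therefore
\[
0\ge\tfrac12\Delta y\ge(K-C)w^{-1}+(K^2-CK)r^{-1}w^{-4}.
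\]
This is impossible for large $K$. So $y\ge0$, which is the first inequality in \eqref{eq:ptw}. In particular $|\psi|^2\le Cw$ where $rw^3\ge1$.

On that region, the $S_1$ component of \eqref{eq:weitz} gives
\begin{equation}\label{eq:psi1}
\tfrac12\Delta|\psi_1|^2+|\nabla'\psi_1|^2+r\big(|\psi|^2+\tfrac w2\big)|\psi_1|^2\le Cr^{-1}w^{-3}\big(|\nabla\psi|^2+w^{-1}\big).
\end{equation}
Put $p=rw^3|\psi_1|^2$. If $B$ is a large constant, then on $\{rw^3\ge B\}$ it follows that
\[
\tfrac12\Delta p+r\big(|\psi|^2+\tfrac w4\big)p\le C_0\big(|\nabla\psi|^2+w^{-1}\big).
\]
Consider $y'=p-C_0u-K'r^{-1}w^{-2}$. At a positive interior maximum, we have $p-C_0u>0$ and $p\ge(K'-C_0K)r^{-1}w^{-2}$. Using \eqref{eq:u}, we would get there
\[
0\le\tfrac12\Delta y'\le\big(-\tfrac14(K'-C_0K)+C+CK'/B\big)w^{-1}.
\]
Choose first $B$ and then $K'$ large. This inequality is then false, and also $y'\le0$ where $rw^3=B$. Hence $y'\le0$ on $\{rw^3\ge B\}$, which gives the second inequality in \eqref{eq:ptw} there. On $\{rw^3\le B\}$ it follows from $r|\psi|^2\le Cw^{-2}$.

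Finally, \eqref{eq:SW} gives $da=ru\,\omega/w+O(r|\psi||\psi_1|)$. Treating the two regions separately yields the third inequality.
\end{proof}

\subsection{Integral estimates}
Define
\[
M=\int e,\qquad \ell=\int\lambda\wedge da,\qquad Q=\int a\wedge da .
\]

\begin{lemma}\label{lem:int}
We have $\|da\|_{L^1}+\|\nabla\psi\|_{L^2}^2\le CM$. Moreover, for a constant $C_1$,
\begin{equation}\label{eq:int}
c\le M\le C_1(\ell+C_1),\qquad |Q|\le Cr^{2/3}M^{4/3}.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:ptw} and from pairing \eqref{eq:weitz} with $\psi$. Let $\chi$ be a cutoff equal to $1$ near $Z$. By \eqref{eq:lyap}, for small $\varepsilon$ the bounded form $\lambda'=\lambda+\varepsilon\,d(\chi h_1)$ satisfies $\lambda'(X)\ge c|X|$. Hence
\[
\ell=\int\lambda'\wedge da\ge cM-C\|w^{-1}\|_{L^2}M^{1/2},
\]
which bounds $M$. For any $\delta>0$, the Green's kernel bounds the coexact part of $a$ pointwise by $C(r\delta+M\delta^{-2})$. Take $\delta=(M/r)^{1/3}$ and multiply by $\|da\|_{L^1}$ to bound $Q$.
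\end{proof}

\begin{lemma}\label{lem:deg}
Put $\kappa=4\pi^2k$. Every element of $\cS(r\omega)$ satisfies one of the following:
\begin{itemize}
\item[(i)] $|Q+2\int a\wedge\theta-\kappa|\le Cr^{3/2}$;
\item[(ii)] we are in setting (E), $\Psi=0$, and $Q\le\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
Multiply the metric by $r$. In the new metric, $\psi$ and $da$ are bounded, and $r\omega$ is bounded with all derivatives. Elliptic regularity for \eqref{eq:SW} on unit balls bounds all derivatives of $\psi$ and $da$. In particular, in the original metric,
\begin{equation}\label{eq:grad}
|\nabla\psi|\le Cr^{1/2}.
\end{equation}
So $D=r^{-1/2}D_a$ is a Dirac operator of uniformly bounded geometry on a manifold of volume $O(r^{3/2})$. Hence $\Tr e^{-D^2}\le Cr^{3/2}$. The local cancellation of \cite[Theorem 2.4]{BF} gives $|\Tr(De^{-tD^2})|\le Cr^{3/2}t^{1/2}$ for $t\le1$. In the formula
\[
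\eta(D)=\pi^{-1/2}\int_0^\infty t^{-1/2}\Tr(De^{-tD^2})\,dt,
\]
the range $t\ge1$ contributes at most $\Tr e^{-D^2}$. Thus $|\eta(D)|\le Cr^{3/2}$, and the Atiyah--Patodi--Singer theorem \cite{APS} gives
\begin{equation}\label{eq:sf}
4\pi^2\SF(a,0)=\int a\wedge(da+2\theta)+O(r^{3/2}).
\end{equation}

The extended Hessians at $(a,\Psi)$ and $(a,0)$ differ by an operator of norm $O(r^{1/2})$. By the heat trace bound, the second has $O(r^{3/2})$ eigenvalues of that size. So \eqref{eq:sf} also holds with $\SF(a,\Psi)$ on the left, and with the spectral flow of all sufficiently close perturbed critical points. Now apply Facts \ref{facts}(1). Limits of irreducible generators satisfy (i). Limits of reducible generators satisfy $Q\le\kappa+Cr^{3/2}$, and hence (i) or (ii).
\end{proof}

\subsection{Convergence to t-orbits}
Let $\mathbf e$ be the Euler class of the plane field $X^\perp$ on $Y\setminus Z$, oriented by $\omega$.

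\begin{prop}\label{prop:conv}
Fix $\omega$. Let $(a_n,\Psi_n)$ solve \eqref{eq:SW} with $\mu=r_n\omega$, where $r_n\to\infty$ and $M\le\bar M$. Then there is a t-orbit $\Gamma$ such that, along a subsequence, every smooth 1-form $b$ satisfies
\begin{equation}\label{eq:conv}
\limsup_n\Big|\int b\wedge da_n-2\pi\int_\Gamma b\Big|\le C_b\bar M^{1/2}.
\end{equation}
Here $C_b$ is independent of the sequence and of $\bar M$. If $b$ is closed and vanishes near $Z$, then $\int_\Gamma b=-\frac12\int b\wedge(c_1(\fs)+\mathbf e)$.
\end{prop}

\begin{proof}
We drop the index $n$. In Steps 1 and 2 we work on a compact subset of $Y\setminus Z$, and constants may depend on it and on $\bar M$.

\emph{Step 1.} The curvature of $\nabla'$ on $S_0$ is $iF$, where $F-da$ is a fixed form of size $O(w^{-2})$. Put $\phi=w^{-1/2}\psi_0$, $t=|\phi|^2$ and $j=\operatorname{Im}\langle\nabla'\phi,\phi\rangle$. Let $\chi$ be nonincreasing, equal to $1$ near $0$, and zero on $[\frac12,\infty)$. Define
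\begin{equation}\label{eq:J}
J=F-d\big((1-\chi(t))\,j/t\big)=\chi(t)F+\chi'(t)\,t^{-1}dt\wedge j .
\end{equation}
This closed form is supported in $V=\{t\le\frac12\}$. Its integral over a disc whose boundary avoids $V$ lies in $2\pi\Z$.

By \eqref{eq:ptw}, $|\psi_1|^2\le C/r$. So $e\ge cr$ on $V$, and $V$ has volume $O(1/r)$. Integrating \eqref{eq:psi1} against a cutoff gives $\|\nabla'\psi_1\|_{L^2}^2\le C/r$. Choose an orthonormal frame with $\omega=w\,e^1\wedge e^2$. On $S_0$ we have $\rho(e^2)=-i\rho(e^1)$, so the Dirac equation gives
\[
|\nabla'_3\phi|+|\nabla'_1\phi-i\nabla'_2\phi|\le C(|\nabla'\psi_1|+1).
\]
Thus $dt\wedge j$ differs from $-2|\langle\nabla'_1\phi,\phi\rangle|^2e^1\wedge e^2$ by $O\big((|\nabla\psi|+1)(|\nabla'\psi_1|+1)\big)$. The integral of this error over $V$ is $O(r^{-1/2})$. By \eqref{eq:ptw}, so is that of $|F-e\,\omega/w|$. Therefore $J$ is bounded in $L^1$, and differs from a nonnegative multiple of $\omega$ by a form tending to zero in $L^1$. Pass to a subsequence along which $J$ converges weakly on $Y\setminus Z$.

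\emph{Step 2.} In a flow box $\mathbb D\times(0,1)$ the limit is closed, and is a nonnegative multiple of $\omega$. So it is given by a measure $m$ on the disc $\mathbb D$. By \eqref{eq:grad}, the ball of radius $cr^{-1/2}$ about a point of $V$ contributes at least $cr^{-1/2}$ to $M$. Hence $V$ is covered by $Cr^{1/2}$ balls of radius $r^{-1/2}$, and some slice $\mathbb D\times\{z_n\}$ meets at most $C$ of them.

For $g\in C_c^\infty(\mathbb D)$, Stokes' theorem and Step 1 show that $\int_{\mathbb D\times\{z\}}gJ\to\int g\,dm$ uniformly in $z$. Using the slices $z_n$, we see that $m$ has finite support and that its weights lie in $2\pi\Z$. So the limit is $2\pi\Gamma$, where $\Gamma$ is a locally finite sum of orbits in $Y\setminus Z$ with positive integer weights. By \S\ref{sec:zero}, there are finitely many of these orbits, and each is closed or a connection.

\emph{Step 3.} The relation $\rho(e^2)=-i\rho(e^1)$ identifies $\operatorname{Hom}(S_0,S_1)$ with the conjugate of $X^\perp$. Hence
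\[
[J]/2\pi=-c_1(S_0)=-\tfrac12(c_1(\fs)+\mathbf e).
\]
This proves the last assertion. On a small sphere about $p\in Z$, the class $\mathbf e$ evaluates to $2\ind(p)$. So the outward flux of $\Gamma$ is $-\ind(p)$, which is \eqref{eq:bdry}.

It remains to prove \eqref{eq:conv}. Adding an exact form to $b$ changes the expression by a constant independent of $\Gamma$, so we may assume that $b$ vanishes on $Z$. Let $\chi_\delta$ cut off the $\delta$-neighborhood of $Z$. Then $d(\chi_\delta b)$ is bounded independently of $\delta$, and \eqref{eq:J} gives
\[
\Big|\int\chi_\delta b\wedge(da-J)\Big|\le C_b\int\big(w^{-2}+w^{-1/2}|\nabla'\psi_0|\big)\le C_b\bar M^{1/2}.
\]
Also $|\int(1-\chi_\delta)b\wedge da|\le C_b\delta\bar M$. Let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Monotonicity and its consequences}

Fix a monotone family and a compact interval $I$ of parameters. Put $f(r,s)=\mathfrak c(r\omega_s)/r$ and $\cS(r,s)=\cS(r\omega_s)$. On $\cS(r,s)$,
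\begin{equation}\label{eq:f}
f=\int a\wedge\omega_s-\frac Q{2r}.
\end{equation}
By Lemma \ref{lem:deriv}, wherever $f$ is differentiable,
\begin{equation}\label{eq:hull}
(\partial_rf,\partial_sf)\in\text{the convex hull of }\big\{(Q/2r^2,\ \ell):(a,\Psi)\in\cS(r,s)\big\}.
\end{equation}
The corresponding statement holds for each partial derivative wherever that derivative exists.

\subsection{A transport inequality}

\begin{lemma}\label{lem:transport}
The function $\tilde f=f+C_1s$ is nondecreasing in $s$. Suppose that $|Q|\le C_2r^{7/4}$ on $\cS(r,s)$ for all $r\ge r_1$ and $s\in I$. Then there is a constant $C_3$, independent of $r_1$ and $k$, such that with $\delta=C_3r_1^{-1/16}$,
\[
\tilde f(r_1,s-\delta)\le\tilde f(r,s)\le\tilde f(r_1,s+\delta)
\]
whenever $r\ge r_1$ and $[s-\delta,s+\delta]\subset I$.
\end{lemma}

\begin{proof}
Monotonicity follows from \eqref{eq:int} and \eqref{eq:hull}. Interpolating the two bounds on $Q$ gives
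\[
|Q|\le\big(Cr^{2/3}M^{4/3}\big)^{3/4}\big(C_2r^{7/4}\big)^{1/4}\le Cr^{15/16}(\ell+C_1).
\]
This inequality passes to convex combinations. So, almost everywhere,
\[
|\partial_r\tilde f|\le\tfrac1{16}C_3\,r^{-17/16}\,\partial_s\tilde f .
\]
It follows that $\tilde f(r,s+C_3r^{-1/16})$ is nonincreasing in $r$, and that $\tilde f(r,s-C_3r^{-1/16})$ is nondecreasing. The value $\tilde f(r,s)$ lies between the two.
\end{proof}

\subsection{The leading term}

\begin{prop}\label{prop:weyl}
In setting (E), suppose that $\cH>0$ on a neighborhood of $I$. For large $k$, uniformly in $s\in I$ and $r\ge\kappa^{4/7}$,
\[
f(r,s)=\sqrt{\kappa\,\cH(s)}+O(\kappa^{13/28}).
\]
\end{prop}

\begin{proof}
Work on a slightly larger interval. Fix $s$, and put $r_1=\kappa^{4/7}$, $r_*=\sqrt{\kappa/\cH}$ and $g(r)=f(r,s)+\kappa/2r$. A reducible solution has $Q=r^2\cH$. So if an element of $\cS(r,s)$ fails alternative (i) of Lemma \ref{lem:deg}, then $r\le r_*$ and $f=r\cH/2$. For large $k$ this happens at $r=1$, where $Q$ is bounded. Let $r_0\le r_*$ be the supremum of the values of $r$ at which it happens. Then
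\[
g(r_0)=\frac{r_0\cH}2+\frac\kappa{2r_0}\ge\sqrt{\kappa\cH},\qquad g(r_*)\le\frac{r_*\cH}2+\frac\kappa{2r_*}=\sqrt{\kappa\cH},
\]
the second by Lemma \ref{lem:lip}. For $r>r_0$, alternative (i) and \eqref{eq:hull} give $|g'|\le Cr^{-1/2}$. Hence $g$ varies by $O(\kappa^{2/7})$ on $[r_0,r_1]$, and $f(r_1,s)=\sqrt{\kappa\cH}+O(\kappa^{3/7})$.

For $r\ge r_1$ we have $\kappa\le r^{7/4}$, so $|Q|\le Cr^{7/4}$. Apply Lemma \ref{lem:transport}, in which now $\delta=O(\kappa^{-1/28})$.
\end{proof}

\subsection{Proving Theorem \ref{thm:A}}

\subsubsection*{The exact case}
Use setting (E), with the $\mathrm{Spin}^c$ structure of a spin structure. Suppose that $\cH>0$ near $I$. Let $\ell_k(s)=\liminf_n\partial_sf(n,s)\ge-C_1$, with $n$ running over the integers, and let $\ell_\infty=\liminf_k\ell_k/\sqrt\kappa$. By Proposition \ref{prop:weyl} and Fatou's lemma, used twice,
\[
\int_{s_1}^{s_2}\ell_\infty\,ds\le\sqrt{\cH(s_2)}-\sqrt{\cH(s_1)}\qquad(s_1<s_2).
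\]
Since $\cH'=2\int\lambda_s\wedge\omega_s$, for almost every $s$ we have
\[
\ell_\infty(s)\le\cH(s)^{-1/2}\int\lambda_s\wedge\omega_s .
\]

Fix such an $s$, and let $k$ run along a subsequence realizing $\ell_\infty(s)$. For each $k$, \eqref{eq:hull} provides elements of $\cS(r_n,s)$ with $r_n\to\infty$ and $\limsup\ell\le\ell_k(s)$. By \eqref{eq:int}, they have $M=O(\sqrt\kappa)$ and $Q/r_n\to0$. Then \eqref{eq:f} and Propositions \ref{prop:conv} and \ref{prop:weyl} give a t-orbit $\Gamma_k$ with
\[
2\pi\int_{\Gamma_k}\alpha_s=\sqrt{\kappa\cH(s)}+o(\sqrt\kappa),\qquad 2\pi\int_{\Gamma_k}\lambda_s\le\sqrt\kappa\,\ell_\infty(s)+o(\sqrt\kappa).
\]
So $\Gamma_k$ is nonempty for large $k$, and (a) follows.

The function $\cH$ is strictly increasing, so it has at most one zero. Where it is negative, reverse the orientation of $Y$ and use the family $-\alpha_{-s}$. This family is monotone, has the same vector fields, and has $\cH>0$.

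\subsubsection*{The non-exact case}
Let $\mathbf u$ be an integral class that is a negative multiple of $[\omega]$. Take $c_1(\fs)=2N\mathbf u$, with $N$ so large that Facts \ref{facts}(3) applies. Choose $B_0$ so that $\theta=\nu\omega$, where $\nu>0$ is a constant. By \eqref{eq:f},
\[
\int a\wedge\theta=\nu\Big(f+\frac Q{2r}-\int\xi_s\wedge da\Big).
\]
Lemma \ref{lem:deg}(i) therefore gives $(1+\nu/r)Q=-2\nu f+O(r^{3/2})$, with constants now depending on the fixed degree $k$. By \eqref{eq:hull}, $|\partial_rf|\le C(r^{-2}|f|+r^{-1/2})$. Hence $|f|\le Cr^{1/2}$ and $|Q|\le Cr^{3/2}$.

Lemma \ref{lem:transport} now shows that $f$ is bounded as $r\to\infty$, locally uniformly in $s$. By Fatou's lemma, $\liminf_n\partial_sf(n,s)$ is finite for almost every $s$. For such $s$, Proposition \ref{prop:conv} gives a t-orbit $\Gamma_N$. Do the same for $N+1$. The difference $\Gamma_{N+1}-\Gamma_N$ is a cycle, and by the last assertion of that proposition it is dual to $-\mathbf u$. This proves (b), and one of the two t-orbits is nonempty. \qed

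\section{Inserting obstacles}

To prove Theorem \ref{thm:B}(b) we need the inequality of Theorem \ref{thm:A}(a) for primitives of $\omega$ that are singular along orbits. We shall hide the singularities inside an obstacle, around which the flow passes undisturbed.

\subsection{The local model}
Let $K$ be a circle or an interval, with coordinate $x$. On $K\times\R^2$ consider $\omega=dx\wedge dy$, whose orbits are the $z$-lines, and put $R=\sqrt{y^2+z^2}$. Let $\mathsf F\subset K$ be a finite set. If $K$ is an interval, we are concerned only with the part between two points of $\mathsf F$.

\begin{lemma}\label{lem:obstacle}
For every $\varepsilon\in(0,1]$ there are a form $\omega^\sharp=\omega+d\xi$ and a function $h^\sharp$ on $\{R\ge\varepsilon/2\}$ with the following properties.
\begin{itemize}
\item[(a)] Outside the tube $\{R\le100\varepsilon\}$, we have $\xi=0$ and $h^\sharp=z$. The function $h^\sharp$ is odd in $z$, and $|\xi|+|d\xi|$ is bounded independently of $\varepsilon$.
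\item[(b)] The zeros of $\omega^\sharp$ are hyperbolic and lie on $\{R=\varepsilon\}$, and $dh^\sharp$ is positive for $\omega^\sharp$.
\item[(c)] The surfaces $\{R=\varepsilon\}$, $\{y=0\}$ and $\{x\in\mathsf F\}$ are invariant.
\item[(d)] There is a diffeomorphism $\pi$ from $\{R>\varepsilon\}$ onto the complement of $\{y=0,\ |z|\le2\varepsilon\}$ with $\pi^*\omega=\omega^\sharp$. It is the identity outside the tube, and it preserves $\{y=0\}$, $\{x\in\mathsf F\}$ and the sign of $z$.
\end{itemize}
\end{lemma}

\begin{proof}
First take $\varepsilon=1$. We start from potential flow past a cylinder. Put
\begin{equation}\label{eq:potential}
y_0=y(1-\chi/R^2),\qquad h_0=z(1+\chi/R^2),
\end{equation}
where $\chi(R)$ decreases slowly from $1$ at $R=10$ to $0$ at $R=100$. For $R\le10$, $h_0+iy_0$ is the Joukowski function of $z+iy$. For $R\ge10$, the map $(y_0,h_0)$ is $C^1$-close to the identity. So $dh_0$ is positive for $dx\wedge dy_0$, and this 2-form vanishes only on the two stagnation curves $y=0$, $z=\pm1$.

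Near $z+iy=-1$, choose a holomorphic coordinate $u+iv$ with $h_0+iy_0=-2+\frac12(u+iv)^2$. Then $\{uv=0\}$ is the union of $\{y=0\}$ and $\{R=1\}$. Let $g$ be a Morse function on $K$ whose critical set contains $\mathsf F$. Let $\chi_1(u,v)$ be a cutoff equal to $1$ near the origin, and let $\tau>0$ be small. For $z\le0$, set
\[
\omega^\sharp=dx\wedge dy_0+\tau\,d\big(\chi_1g'(x)(u\,dv-v\,du)\big),\qquad h^\sharp=h_0-\tau\chi_1g .
\]
Extend so that $\omega^\sharp$ is invariant, and $h^\sharp$ is odd, under $z\mapsto-z$. Where $\chi_1=1$, the vector field is a positive multiple of
\[
(1+\tau g'')\,u\,\partial_u-(1-\tau g'')\,v\,\partial_v-2\tau g'\,\partial_x .
\]
This gives (b) near the stagnation curves, and (b) holds elsewhere because $\tau$ is small. In the same way, $h_0$ is strictly increasing along orbits off the stagnation curves. The added 1-form pulls back to zero on the surfaces in (c), so they remain invariant.

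The stagnation curve at $z=-1$ is normally hyperbolic. Its stable surface is $\{y=0\}$, and its unstable surface is the cylinder. So the backward orbit of a point with $R>1$ and $z\le0$ leaves the tube. Define the first two coordinates of $\pi$ to be the values of $(x,y)$ where it leaves, and the third to be $h_0$. For $z\ge0$ use the forward orbit. Every orbit that enters with $y\ne0$ reaches $z=0$, and by symmetry it leaves with its original $(x,y)$. So the two definitions fit together smoothly. Orbits that enter with $y=0$ converge to the stagnation curve, where $h_0=-2$. This proves (d).

For general $\varepsilon$, rescale $(y,z)$, $\omega^\sharp$ and $h^\sharp$ by $\varepsilon$. Choosing $\tau$ small in terms of $\varepsilon$ gives the bound in (a).
\end{proof}

\subsection{Singular primitives}
Let $\cA(\omega)$ be the set of $L^1$ 1-forms $\alpha$ such that $d\alpha=\omega-\Theta$, where $\Theta$ is a finite real combination of elements of $\cP(\omega)$. Such a $\Theta$ is a cycle dual to $[\omega]$, and every cycle of this kind occurs. When nonempty, $\cA(\omega)$ is an affine space.

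We shall use the following observation twice. Suppose that a bounded measurable 2-form $\sigma$ annihilates all smooth closed 1-forms. Then $\sigma=d\beta$, with $\beta$ in $W^{1,p}$ for every $p<\infty$, and in particular continuous. Smoothing $\beta$ shows that, for any $L^1$ form $\alpha$ and cycle $\Theta$ of finite length with $d\alpha=\omega-\Theta$,
\begin{equation}\label{eq:pair}
\int\alpha\wedge d\beta=\int\beta\wedge\omega-\int_\Theta\beta .
\end{equation}

Call a continuous 1-form $b$ \emph{robust} for $\omega$ if there is $c>0$ such that $\int_\gamma b\ge c\len(\gamma)$ for all $\gamma\in\cP(\omega+d\xi)$ and all sufficiently small $\xi$.

\begin{prop}\label{prop:key}
Let $\omega$ have hyperbolic zeros. If $\alpha\in\cA(\omega)$ and $b$ is robust, then
\[
\int\big((\alpha+b)\wedge\omega\big)_+\ \ge\ \int\alpha\wedge\omega .
\]
\end{prop}

\begin{proof}
Suppose instead that
\begin{equation}\label{eq:false}
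\int\big((\alpha+b)\wedge\omega\big)_+<\int\alpha\wedge\omega .
\end{equation}
This survives $L^1$-small changes of $\alpha\wedge\omega$ and $b\wedge\omega$. We may assume that $b$ is smooth. Let $\gamma_j$ be the closed orbits, and $\delta_i$ the connections, in $\Theta=\omega-d\alpha$. Replacing $(\alpha,\omega)$ by $(\alpha+\xi,\omega+d\xi)$, we may assume by Lemma \ref{lem:normal} that the $\delta_i$ are transverse and that the $\gamma_j$ are in the normal form \eqref{eq:normal}. Below, $p$ denotes a zero of index $-1$ and $q$ a zero of index $+1$.

\emph{Step 1: invariant discs.}
Choose a point $m_i$ on each $\delta_i$. For every $p$, take a small disc in $W^u(p)$, and extend it by thin fingers along those $\delta_i$ that issue from $p$, as far as $m_i$. This gives a disc $D_p$, whose boundary $K_p$ we take transverse to the flow. Define $D_q\subset W^s(q)$ and $K_q$ in the same way. Since the $\delta_i$ are transverse, the discs can be chosen to meet only at the $m_i$. Let $D$ be their union, and let $G$ be the graph formed by their boundaries.

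The graph $G$ lies in a thin surface $\Sigma$ transverse to the flow. Fix a small $t_0>0$, and let $h$ be the flow time from $\Sigma$ on the flow box $\Sigma\times[-3t_0,3t_0]$. Extend $h$ to a neighborhood of $D$ so that $dh$ is positive. To do so along $D_p$, continue the flow time until close to $p$, and there interpolate monotonically along the flow to $h_2$ minus a large constant. Treat $D_q$ symmetrically. Let $A_p$ be the annulus swept out by $K_p$ between the times $t_0$ and $2t_0$.

\emph{Step 2: moving the singularities.}
Since $\Theta$ is a cycle, we can replace its part in each disc by a 1-chain in the boundary of that disc with the same end points. This gives a homologous cycle $\Theta'$, supported on $G\cup\bigcup\gamma_j$. Choose an $L^1$ form $\alpha'$, smooth off this set, with $d\alpha'=\omega-\Theta'$. Near $\gamma_j$, write $v_1+iv_2=\sqrt{2\varrho}\,e^{i\vartheta}$. After subtracting an exact form, we may assume that near $\gamma_j$
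\begin{equation}\label{eq:std}
\alpha'=(\varrho+c_j)\,d\vartheta+(P+c_j')\,dz
\end{equation}
for constants $c_j$ and $c_j'$.

We claim that $\alpha\wedge\omega$ is an $L^1$ limit of forms $(\alpha'+\varpi)\wedge\omega$, with $\varpi$ smooth and closed. By the Hahn--Banach theorem and \eqref{eq:pair}, it suffices to show that $\int_{\Theta-\Theta'}\beta=0$ whenever $\beta$ is continuous and $d\beta=g\omega$ with $g\in L^\infty$. In a flow box, the closed form $g\omega$ is pulled back from a transversal. So there $\beta$ is the sum of the differential of a $C^1$ function and a continuous form pulled back from the transversal. Hence $\beta$ is locally exact on any invariant surface, away from the zeros. Its period around the center of $D_p$ or $D_q$ vanishes, as one sees by shrinking the loop. Since $\Theta-\Theta'$ is a sum of cycles in these discs, the claim follows.

An $L^1$-small exact change makes $\varpi$ a constant multiple of $dz$ near each $\gamma_j$. So we may now assume that $\alpha$ itself is smooth off $G\cup\bigcup\gamma_j$, has $d\alpha=\omega$ there, and has the form \eqref{eq:std}.

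We also arrange that $b$ vanishes on $Z$ and near $G$. For the first, subtract a bounded exact form supported in tiny balls, with primitive vanishing on $Z$. This changes no integral over an orbit. For the second, multiply $b$ by a cutoff. The form stays robust, because orbits of nearby flows spend a uniformly small fraction of their length near $\Sigma$. Finally, choose $C_0$ so that $|\int b|\le C_0$ over every orbit segment in $D$.

\emph{Step 3: the obstacle.}
Near each $K_p$, take $z=h$. Choose coordinates $(x,y)$ on $\Sigma$, extended to be constant along the flow, such that $\omega=dx\wedge dy$, $K_p=\{y=z=0\}$, and the curves $K_q$ cross $K_p$ along lines $x=\text{const}$. Let $\mathsf F$ be the set of these constants, and apply Lemma \ref{lem:obstacle} with a small radius $\varepsilon_1$. Add $\xi$ to $\alpha$, and replace $h$ by $h^\sharp$. Let $T_1$ be the union of the solid tori $\{R\le\varepsilon_1\}$.

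The part of each $K_q$ outside the interior of $T_1$ is a circle or a union of arcs. It lies in $\{h=0\}$, is transverse to the new flow, and ends transversely on the invariant surface $\partial T_1$. Choose coordinates along it as before, now with $\partial T_1$ given by $x\in\mathsf F$. Apply Lemma \ref{lem:obstacle} again, with $\varepsilon_2\ll\varepsilon_1$, continuing the model slightly into $T_1$.

Lastly, replace each $\gamma_j$ by the torus $\{\varrho=0\}$, and glue in a solid torus beyond it. Since $P$ is even in $v$, it is a polynomial in $\varrho$. So \eqref{eq:std} extends smoothly to slightly negative $\varrho$. Its differential has no zeros, $dz$ is positive for it, and the torus $\{\varrho=0\}$ is invariant.

Call the resulting closed manifold $Y^\sharp$. Let $T\subset Y^\sharp$ be the union of $T_1$, the cylinders of radius $\varepsilon_2$, and the glued solid tori. The graph $G$ lies in the interior of $T$. So we have a smooth 1-form $\alpha^\sharp$ on a neighborhood of the closure of $Y^\sharp\setminus T$. The form $\omega^\sharp=d\alpha^\sharp$ has hyperbolic zeros, and no orbit crosses $\partial T$. Composing the maps of Lemma \ref{lem:obstacle}(d) gives a diffeomorphism
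\[
\pi\colon Y^\sharp\setminus T\longrightarrow Y\setminus\Big(G^+\cup\bigcup\gamma_j\Big),\qquad\pi^*\omega=\omega^\sharp .
\]
Here $G^+$ consists of short orbit segments through the points of $G$. The map $\pi$ is the identity outside the tubes, and $\pi^{-1}(D)\subset D$. We take the tubes disjoint from the annuli $A_p$ and from the support of $b$, and we put $b=0$ on $T$.

Extend $\alpha^\sharp$ over $T$ by multiplying it by a cutoff $\chi$ that falls from $1$ to $0$ in a thin collar just inside $T$. Because
\[
(\chi\alpha^\sharp)\wedge d(\chi\alpha^\sharp)=\chi^2\,\alpha^\sharp\wedge d\alpha^\sharp,
\]
this makes $\int_T|\alpha^\sharp\wedge\omega^\sharp|$ as small as we like. A small perturbation inside $T$ makes all the zeros hyperbolic. Subtracting an exact form supported in tiny balls makes $\alpha^\sharp$ vanish at every zero. By Lemma \ref{lem:obstacle}(a) and the integrability of $\alpha$, the tubes contribute little to either side of \eqref{eq:false}. So \eqref{eq:false} holds for $(\alpha^\sharp,b,\omega^\sharp)$ on $Y^\sharp$.

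\emph{Step 4: a monotone family.}
Let $N_0$ be the union of $\partial T$, $D\setminus T$, the annuli $A_p$, and the zeros inside $T$. It is a compact set of measure zero. Near it there is a closed positive form $\lambda_0$: take $dz$ near the tori $\{\varrho=0\}$, $dh_2$ near the zeros inside $T$, and $dh$ elsewhere. Multiplying $\lambda_0$ by a large constant, we can make
\[
\lambda_0(X^\sharp)\ge|\alpha^\sharp(X^\sharp)|+|b(X^\sharp)|+|X^\sharp|^2\quad\text{near }N_0,
\]
and also $\int(\lambda_0-\alpha^\sharp-b)\ge2C_0$ over each orbit segment that crosses an annulus $A_p$.

Away from $N_0$, choose a smooth form $\lambda_1$ such that $\lambda_1(X^\sharp)$ slightly exceeds $((\alpha^\sharp+b)(X^\sharp))_+$. Patch $\lambda_0$ to $\lambda_1$ by a partition of unity, using $\lambda_0$ only in a very thin neighborhood of $N_0$. By \eqref{eq:false}, the resulting positive form $\lambda$ satisfies
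\begin{equation}\label{eq:gap}
0<\int_{Y^\sharp}\lambda\wedge\omega^\sharp<\int_{Y^\sharp}\alpha^\sharp\wedge\omega^\sharp .
\end{equation}

Near each $\gamma_j$ the form $\lambda$ is a constant multiple of $dz$, and near the rest of $\partial T$ it is exact. So $\pi_*d\lambda$, extended by zero, equals $d\bar\lambda$ for a smooth form $\bar\lambda$ on $Y$, and it vanishes near $D\cup G^+$. Apply Lemma \ref{lem:principal} to the family $\omega+s\,d\bar\lambda$, for small $s$. Take for $N$ the tubes together with a thin neighborhood of $D\cup\bigcup A_p\cup\bigcup\gamma_j$. We get a small $\xi$ such that, for almost every small $s$, all connections of
\[
\bar\omega_s=\omega+d\xi+s\,d\bar\lambda
\]
are principal. Put $\alpha_s=\alpha^\sharp+\xi+s\lambda$. For small $s$, the forms $d\alpha_s$ are a monotone family on $Y^\sharp$. They agree with $\omega^\sharp$ near $N_0$, and with $\pi^*\bar\omega_s$ outside $T$. If $\xi$ and $s$ are small enough, the form $\lambda-\alpha_0-b$ is nonnegative along the orbits of $d\alpha_s$.

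\emph{Step 5: the contradiction.}
By \eqref{eq:gap} and Theorem \ref{thm:A}(a), for almost every small $s$ the form $d\alpha_s$ has a t-orbit with $\int_\Gamma\alpha_s>(1+s)\int_\Gamma\lambda$. So it has a closed orbit or connection $\gamma$ with
\begin{equation}\label{eq:contra}
\int_\gamma(\lambda-\alpha_0)<0 .
\end{equation}
Choose $s$ so that, in addition, all connections of $\bar\omega_s$ are principal. The integrand in \eqref{eq:contra} is nonnegative in $T$ and on $N_0$. So $\gamma$ lies outside the invariant set $T$, and $\pi(\gamma)$ is not contained in $D$.

If $\gamma$ is closed, then so is $\pi(\gamma)$, and robustness gives $\int_\gamma(\lambda-\alpha_0)\ge\int_{\pi(\gamma)}b\ge0$.

If $\gamma$ is a connection, then each end of $\pi(\gamma)$ is a zero or lies on $G^+$. It cannot terminate at a curve $K_p$ or originate at a curve $K_q$, since it would then lie in $D$. So the full orbit of $\bar\omega_s$ containing it is a connection, and hence is principal. Thus $\pi(\gamma)$ is the part of a principal connection between some $K_p$ and some $K_q$. Robustness gives $\int_{\pi(\gamma)}b\ge-2C_0$. As $\gamma$ crosses $A_p$, we get $\int_\gamma(\lambda-\alpha_0)\ge2C_0+\int_{\pi(\gamma)}b\ge0$.

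Both cases contradict \eqref{eq:contra}.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Generic forms}
Let $\cB(\omega)$ be the cone of continuous 1-forms whose integral over every element of $\cP(\omega)$ is nonnegative. Call a continuous 1-form \emph{null} if all these integrals vanish.

\begin{lemma}\label{lem:generic}
Let $\omega_*$ be a rational closed 2-form. For generic $\xi$, the form $\omega=\omega_*+d\xi$ has hyperbolic zeros, satisfies Theorem \ref{thm:B}(a), and has the following properties.
\begin{itemize}
\item[(G1)] $\cA(\omega)$ is nonempty.
\item[(G2)] Every element of $\cB(\omega)$ is a uniform limit of robust forms.
\end{itemize}
\end{lemma}

\begin{proof}
Exact perturbations realize arbitrary divergence-free 1-jets, so hyperbolicity of the zeros is an open and dense condition. Given such a form, take a monotone family through it as in \S\ref{sec:zero}. By Lemma \ref{lem:principal} and Theorem \ref{thm:A}, some nearby form has only principal connections and satisfies the conclusions of that theorem. By \eqref{eq:bdry}, each of its t-orbits has exactly one connection at each zero, and so pairs off the zeros. If $[\omega_*]\ne0$, Theorem \ref{thm:A}(b) gives (G1); otherwise (G1) is trivial. Lemma \ref{lem:normal} makes the finitely many orbits involved persistent. So the pairing and (G1) hold on an open dense set.

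Let $\{b_j\}$ be a countable, uniformly dense set of smooth 1-forms. Let $O_j$ be the open set of those $\xi$ for which some nondegenerate closed orbit or transverse connection has negative $b_j$-integral. By Lemma \ref{lem:normal}, $\xi\in\overline{O_j}$ whenever $b_j\notin\cB(\omega)$. A generic $\xi$ lies on the boundary of no $O_j$. For such $\xi$, if $b_j\in\cB(\omega)$, then $b_j$ also lies in $\cB(\omega+d\xi')$ for all small $\xi'$.

By \S\ref{sec:zero}, there is a smooth form $\lambda$ with $\int_\gamma\lambda\ge\len(\gamma)$ for all closed orbits and connections of nearby forms: cut off a large multiple of $*\omega$ near $Z$. Given $b\in\cB(\omega)$ and $\varepsilon>0$, choose $b_j$ within $\varepsilon$ of $b+\varepsilon\lambda$. Then $b_j\in\cB(\omega)$, and $b_j+\varepsilon\lambda$ is robust. This proves (G2).
\end{proof}

\begin{prop}\label{prop:dual}
Let $\omega$ have hyperbolic zeros and satisfy (G1) and (G2). For either choice of sign there is a null form $\beta$, with $d\beta\in L^\infty$, such that
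\[
\pm\int\beta\wedge\omega\ge0,\qquad\text{and}\qquad\int b\wedge d\beta=\int b\wedge\omega\quad\text{for every null form }b .
\]
\end{prop}

\begin{proof}
For $g\in L^\infty(Y)$ with $0\le g\le1$, and $(\alpha,b)\in\cA(\omega)\times\cB(\omega)$, put
\[
\Phi(g;\alpha,b)=\int\big(g(\alpha+b)-\alpha\big)\wedge\omega .
\]
By (G2) and Proposition \ref{prop:key}, $\max_g\Phi\ge0$ for each $(\alpha,b)$. The functions $g$ form a weak-$*$ compact convex set, on which $\Phi$ is affine and continuous, and $\Phi$ is also affine in $(\alpha,b)$. By the minimax theorem \cite{Fa}, a single $g$ has $\Phi\ge0$ for all $(\alpha,b)$. With $\sigma=(1-g)\omega$, this says that
\[
\int b\wedge(\omega-\sigma)\ge\int\alpha\wedge\sigma\qquad\text{for all }\alpha\in\cA(\omega),\ b\in\cB(\omega).
\]

If $b$ is null, then so are all its real multiples, and the left side must vanish. Taking $b=0$ shows that the affine function $\alpha\mapsto\int\alpha\wedge\sigma$ is nonpositive on $\cA(\omega)$, and hence constant. In particular $\sigma$ annihilates closed forms, so $\sigma=d\beta$ with $\beta$ continuous. By \eqref{eq:pair}, $\beta$ integrates to zero over every null-homologous cycle made of elements of $\cP(\omega)$. So its integral over a combination of such elements depends only on the class of that combination in $H_1(Y,Z;\R)$. Subtracting a smooth closed form makes $\beta$ null. Then \eqref{eq:pair} gives $\int\beta\wedge\omega=\int\alpha\wedge\sigma\le0$.

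For the other sign, reverse the orientation of $Y$ and replace $\omega$ by $-\omega$. This does not change the vector field, so (G1) and (G2) still hold. If $\beta'$ is the form obtained for these data, take $\beta=-\beta'$.
\end{proof}

\subsection{Proving Theorem \ref{thm:B}}
Fix a rational class and a nonempty open set $U\subset Y$. Having hyperbolic zeros, together with a nondegenerate closed orbit or transverse connection through $U$, is an open condition. We show that it is dense in this class.

Suppose not. By Lemma \ref{lem:normal}, there is then a nonempty open set $\mathcal V$ of forms $\omega$ in the class, with hyperbolic zeros, such that no element of $\cP(\omega)$ meets $U$. Shrinking $\mathcal V$, choose a small 1-form $\zeta$, supported in $U$ away from the zeros, with $\int\zeta\wedge\omega>0$ for all $\omega\in\mathcal V$. A residual set meets its translate in a residual set. So there are forms $\omega_0$ and $\omega_1=\omega_0+d\zeta$ in $\mathcal V$ that both satisfy (G1) and (G2).

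These two forms agree outside $U$, so $\cP(\omega_0)=\cP(\omega_1)$. They therefore have the same null forms, and $\zeta$ is one of them. Proposition \ref{prop:dual} gives null forms $\beta_0$ and $\beta_1$ with
\[
\int\beta_0\wedge\omega_0\ge0\ge\int\beta_1\wedge\omega_1,\qquad\int b\wedge d\beta_i=\int b\wedge\omega_i\quad\text{for null }b .
\]
Applying the last identity with $b=\beta_0$, $\beta_1$ and $\zeta$, we find
\begin{align*}
\int\beta_0\wedge d\beta_1&=\int\beta_0\wedge\omega_0+\int\zeta\wedge d\beta_0\ \ge\ \int\zeta\wedge\omega_0>0,\\
\int\beta_1\wedge d\beta_0&=\int\beta_1\wedge\omega_1-\int\zeta\wedge d\beta_1\ \le\ -\int\zeta\wedge\omega_1<0 .
\end{align*}
But the two left sides are equal, by Stokes' theorem. This contradiction proves density.

Let $U$ run over a countable base. Together with Lemma \ref{lem:generic}, this proves the theorem within a rational class. Property (a), and the property just considered for each $U$, are open among all closed 2-forms. They are also dense there, because rational classes are dense in $H^2(Y;\R)$. This proves the assertion about all divergence-free vector fields. \qed

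\subsection{Proving Theorem \ref{thm:C}}
Let $\Omega$ be the symplectic form. By Sard's theorem, it suffices to work near a common regular value $E_0$ of $H$ and $H|_\Lambda$. Let $L$ be a component of $\Lambda\cap H^{-1}(E_0)$, and let $Y$ be the component of the level that contains it. Put $s=H-E_0$.

Near $L$ the Hamiltonian vector field is nowhere tangent to $\Lambda$. Choose a hypersurface there that contains $\Lambda$ and is transverse to this field, and let $z$ be the flow time from it. The Hamiltonian flows of $s$ and $z$ commute, and the second preserves $\Lambda$. Choose Darboux coordinates $(x,y)$ along $L$ in the surface $\{s=z=0\}$, with $x\in\R/2\pi\Z$, and extend them by the two flows. Changing the sign of $z$ if necessary, we get
\[
\Omega=dx\wedge dy+ds\wedge dz,\qquad\Lambda=\{y=z=0\}.
\]
Extend $\partial_s$ to trivialize a neighborhood of $Y$, and write $\Omega=\omega_s+ds\wedge\lambda_s$. Then $\partial_s\omega_s=d\lambda_s$. With $Y$ oriented by $\lambda_s\wedge\omega_s$, this is a monotone family without zeros. Near $L$ we have $\omega_s=dx\wedge dy$ and $\lambda_s=dz$.

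We now create two zeros. Rescale a thin tube about $L$ so that \eqref{eq:potential} applies, and replace $\omega_s$ there by $dx\wedge dy_0$. Delete $\{R<1\}$, and collapse the $x$-circles in $\{R=1\}$. Call the resulting circle the axis. Put $t=R-1$, and use $\sqrt t$ as the radial coordinate about the axis. This gives a closed manifold $Y'$. Writing $z+iy=Re^{i\varphi}$, we have $y_0=(R-R^{-1})\sin\varphi$. So $y_0\,dx$ is smooth on $Y'$. Near the axis, the vector field is
\[
(2t\cos\varphi+O(t^2))\,\partial_t-(2\sin\varphi+O(t))\,\partial_\varphi .
\]
It has two hyperbolic zeros: $p$ at $\varphi=0$, of index $-1$, and $q$ at $\varphi=\pi$, of index $+1$. Their one-dimensional separatrices make up the axis.

Along the flow, the derivative of $h_0$ is at least $c(\sin^2\varphi+t^2)$ near the axis, and that of $t\cos\varphi$ is $2t+O(t^2)$. So adding to $h_0$ a small multiple of $t\cos\varphi$, cut off outside a neighborhood of the zeros, gives a function with positive differential. Replace $\lambda_s$ in the tube by this differential. We obtain a monotone family $\omega'_s$ on $Y'$.

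This family is rational. Indeed, $\omega_0$ has a primitive equal to $(c_0-y)\,dx$ near $L$, for a constant $c_0$. Replacing it by $(c_0-y_0)\,dx$ gives a primitive of $\omega'_0$ off the axis, with singular part $c_0\,dx$. So $[\omega_0']$ is $\pm2\pi c_0$ times the Poincar\'e dual of the axis.

By Theorem \ref{thm:A}, for almost every $s$ the form $\omega_s'$ has a t-orbit. Its boundary is $q-p$, so it contains a connection issuing from $p$. This connection lies in $W^u(p)$, and leaves the tube along $\{y=0,\ z>0\}$. It avoids the axis, so it ends at $q$, arriving along $\{y=0,\ z<0\}$. At every other passage through the tube, it leaves with the same $(x,y)$ with which it entered. It therefore determines an orbit of $\omega_s$ from $L$ to $L$, which is the required chord. \qed

\subsection{Proving Corollary \ref{cor:curl}}
In both cases the vector field is dual to a 1-form whose differential vanishes at its zeros. So its linearization at a zero is symmetric and invertible, and hence hyperbolic. In the first case, $(1+\varkappa s)\,d\alpha$ is a monotone family for small $s$, with $\lambda_s=\varkappa\alpha$. In the second, the constant family $\omega+s\,d{*\omega}$ is monotone, with $\lambda_s=*\omega$. In neither family do the orbits depend on $s$. Apply Theorem \ref{thm:A}. \qed

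\end{document}
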